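\documentclass[leqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{\indent\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\indent\sc Lemma}
\newtheorem{proposition}[theorem]{\indent\sc Proposition}
\newtheorem{corollary}[theorem]{\indent\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\indent\sc Definition}
\newtheorem{remark}[theorem]{\indent\sc Remark}
\newtheorem{example}[theorem]{\indent\sc Example}
\newtheorem{notation}[theorem]{\indent\sc Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Li}{\mathrm{Li}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\bc}{\boldsymbol{c}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}

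\title{Linear independence of polylogarithms\\ at algebraic points of large height}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $0\le x<1$ be rational and let $\Phi_s(x,z)=\sum_{l\ge1}z^l/(l+x)^s$ be the $s$-th Lerch function. We give an explicit criterion for the linear independence, over a number field, of $1$ and the $rm$ values $\Phi_s(x,\alpha_i/\beta)$, $1\le s\le r$, $1\le i\le m$. Let $h$ be the logarithmic height of the tuple of points and $e^{-\Lambda}$ its normalized distance to the origin. The criteria of David, Hirata-Kohno and Kawashima require $\Lambda>\frac{rm}{rm+1}h$. We show that $\Lambda\gg h^{2/3}(\log h)^{1/3}$ is enough, with the same exponent for all $r$ and $m$, at complex and at $p$-adic places. In particular, for integers $b\ge16$ and $a\neq0$, the numbers $1,\Li_1(a/b),\ldots,\Li_r(a/b)$ are linearly independent over $\Q$ as soon as
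$|a|\le b\exp\bigl(-3(r\log b)^{2/3}(\log\log b)^{1/3}\bigr)$.
We also treat several shifts at once, and we exclude algebraic values of small degree.
\end{abstract}

\noindent\textit{Key words}: Lerch function, polylogarithms, linear independence, $G$-functions, Siegel's lemma, zero estimate.

\section{Introduction}

For a rational number $0\le x<1$ and an integer $s\ge0$, the $s$-th Lerch function is
$$
\Phi_s(x,z)=\sum_{l=1}^{\infty}\frac{z^{l}}{(l+x)^s},\qquad |z|<1 .
$$
The case $x=0$ gives the polylogarithm $\Li_s(z)$. These are $G$-functions, and they satisfy
\begin{equation}\label{diffeq}
\Bigl(z\frac{d}{dz}+x\Bigr)\Phi_s(x,z)=\Phi_{s-1}(x,z)\quad(s\ge1),\qquad \Phi_0(x,z)=\frac{z}{1-z}.
\end{equation}

Let $K$ be a number field, let $\alpha_1,\ldots,\alpha_m\in K^\times$ be pairwise distinct, and let $\beta\in K^\times$. We ask when the $rm+1$ numbers
\begin{equation}\label{values}
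1,\qquad \Phi_s(x,\alpha_i/\beta)\quad(1\le i\le m,\ 1\le s\le r)
\end{equation}
are linearly independent over $K$. The known answers compare two quantities, defined precisely in Section~2. One is the logarithmic height $h$ of $(\alpha_1:\cdots:\alpha_m:\beta)$. The other is a number $\Lambda\le h$ which measures how close the points $\alpha_i/\beta$ are to the origin. For a single reduced fraction $a/b$ we have $h=\log b$ and $\Lambda=\log(b/|a|)$.

Niki\v{s}in \cite{N} and Hata \cite{Ha} treated one rational point by means of explicit Pad\'e approximants. David, Hirata-Kohno and Kawashima \cite[Theorem~2.1]{DHK1} extended this approach to $m$ points in any number field, and they refined their criterion in \cite[Theorem~1]{DHK2}. The refined condition has the form
\begin{equation}\label{old}
(rm+1)\Lambda>rm\,h+c(r,m,x),\qquad c(r,m,x)>0 .
\end{equation}
Several shifts are considered in \cite{DHK3}, and multiple polylogarithms in \cite{Ka}, under conditions of the same kind. For $m=1$, condition \eqref{old} forces $|a|<b^{1/(r+1)}$, and it never holds at a point such as $1/(b\sqrt2)$. For the dilogarithm, Tan and Zhang \cite{TZ}, building on Rhin and Viola \cite{RV}, recently proved that $\Li_2(a/b)$ is irrational when $b>(4e^4/27)|a|^3$.

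We replace \eqref{old} by an explicit condition which, for fixed $r$, $m$, $x$ and $\alpha_1,\ldots,\alpha_m$, reads
\begin{equation}\label{new}
\Lambda\gg h^{2/3}(\log h)^{1/3}.
\end{equation}

\begin{remark}
The general theory of $G$-functions also goes beyond \eqref{old} when $h$ is very large. Following Galochkin \cite{G} and Bombieri \cite{Bo}, one works with all the monomials of degree at most $L$ in the $rm$ functions; see also \cite{An}, \cite{CC}, \cite{VX}, and \cite{Orr} for explicit constants in the case of global relations. This leads to conditions $\Lambda\gg h^{\theta}$ with $\theta<1$. However, the differential system then has rank $\binom{L+rm}{rm}$, and the exponents $\theta$ obtained in this way tend to $1$ as $rm$ grows. Thus the mere existence of an exponent below $1$ is not new. The new features of \eqref{new} are an exponent independent of $r$ and $m$, and a small explicit constant which is polynomially bounded in $r$ and $m$. For $r=1$, Baker's theorem \cite{Ba} is of course much stronger.
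\end{remark}

\begin{remark}
One expects $1,\Li_1(\xi),\ldots,\Li_r(\xi)$ to be linearly independent over $\overline{\Q}$ for every algebraic $\xi\in\C$ with $0<|\xi|<1$. We do not prove this. For $r\ge2$ we have not been able to remove the height from the condition, nor to lower the exponent $2/3$. Also, when $\Lambda$ is very close to $h$, for instance at the points $1/b$, explicit Pad\'e approximants give better numerical constants than ours.
\end{remark}

The proof does not approximate the $rm$ functions simultaneously. Given a hypothetical relation, we encode all its coefficients in one series $F(z,y)$, which is a polynomial in an extra variable $y$ standing for $\log(\beta z)$. This logarithm vanishes at $z=1/\beta$, so it introduces no new transcendental number. The ring generated by $y$ and $F$ over $K(z)$ is stable under differentiation. Hence the first $L$ powers of $F$ belong to a differential system of rank about $rL^2/2$, instead of $\binom{L+rm}{rm}$. Moreover, the relation makes all the functions of this system algebraic at $1/\beta$, so a single non-zero value suffices for the product formula.

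The remaining tools are classical: Siegel's lemma, Galochkin's treatment of the denominators of products, and a zero estimate in the tradition of Shidlovsky's lemma (compare \cite{BB}, \cite{Fi}, \cite{FR}), which we prove directly. The idea of letting the coefficients of a linear form move along the adjoint differential system comes from the graded Pad\'e approximations of Chudnovsky \cite{Ch}; see also \cite{Z}, \cite{FR}.

\section{Notation and main results}

Let $K$ be a number field. For a place $v$ of $K$, let $|\cdot|_v$ be the absolute value which extends the usual real or $p$-adic absolute value of $\Q$, and put $n_v=[K_v:\Q_v]/[K:\Q]$. We set $\epsilon_v=1$ if $v$ is archimedean and $\epsilon_v=0$ otherwise. For a non-zero vector $\boldsymbol{a}$ with coordinates in $K$, put
$$
\|\boldsymbol{a}\|_v=\max_i|a_i|_v,\qquad h(\boldsymbol{a})=\sum_v n_v\log\|\boldsymbol{a}\|_v .
$$
This is the absolute \emph{projective} height, so the Weil height of a number $a$ is $h(1,a)$. The norms and the height of a polynomial are those of its vector of coefficients.

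Let $x\in\Q\cap[0,1)$ have denominator $q$. With $\varphi$ denoting Euler's function, put
$$
\delta(x)=\frac{q}{\varphi(q)}\sum_{\substack{1\le j\le q\\ (j,q)=1}}\frac1j,\qquad
\mu(x)=q\prod_{p\mid q}p^{1/(p-1)},\qquad H_L=\sum_{j=1}^L\frac1j .
$$
Since $q/\varphi(q)=\prod_{p\mid q}(1+1/p+1/p^2+\cdots)$, we have $H_q\le\delta(x)\le q$. In particular $\delta(0)=1$.

Let $r,m\ge1$, let $\ba=(\alpha_1,\ldots,\alpha_m)\in(K^\times)^m$ have pairwise distinct coordinates, and let $\beta\in K^\times$. Let $S$ be a non-empty finite set of places $v$ of $K$ with $\|\ba\|_v<|\beta|_v$, so that the series \eqref{values} converge in $K_v$. Put
$$
h=h(\alpha_1,\ldots,\alpha_m,\beta),\qquad \Lambda=\sum_{v\in S}n_v\log\frac{|\beta|_v}{\|\ba\|_v}.
$$
Then $0<\Lambda\le h-h(\ba)\le h$. Note that $h(\ba)=0$ when $m=1$.

\begin{theorem}\label{main}
Let $S=\{v\}$ and assume that
$$
\Lambda^3\ \ge\ 32\,rm\,h^2\Bigl(h(\ba)+r\,\delta(x)\log\frac{12h}{\Lambda}\Bigr).
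$$
Then the $rm+1$ elements \eqref{values} of $K_v$ are linearly independent over $K$.
\end{theorem}

This is the case $d=1$, $S=\{v\}$ of the next theorem.

\begin{definition}\label{defrel}
A \emph{relation of degree $d$ on $S$} consists of a non-zero vector $\bc=(c_{i,s})\in K^{rm}$ and an irreducible polynomial $f\in K[X]$ of degree $d$ such that
$$
f\Bigl(\sum_{i=1}^m\sum_{s=1}^r c_{i,s}\Phi_s(x,\alpha_i/\beta)\Bigr)=0\quad\text{in $K_v$, for every $v\in S$.}
$$
\end{definition}

\begin{theorem}\label{general}
Let $d\ge1$ be an integer and assume that
\begin{equation}\label{cond}
\Lambda^3\ \ge\ 32\,d^2rm\,h^2\Bigl(h(\ba)+r\,\delta(x)\log\frac{12dh}{\Lambda}\Bigr).
\end{equation}
Then there is no relation of degree at most $d$ on $S$.
\end{theorem}

\begin{corollary}\label{rational}
Let $a,b$ be integers with $b\ge16$ and $0<|a|<b$. If
$$
\log\frac{b}{|a|}\ \ge\ 3\,(r\log b)^{2/3}(\log\log b)^{1/3},
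$$
then $1,\Li_1(a/b),\ldots,\Li_r(a/b)$ are linearly independent over $\Q$.
\end{corollary}

\begin{corollary}\label{shifts}
Let $S=\{v\}$, let $q\ge1$ be an integer, and assume that
$$
\Lambda^3\ \ge\ 32\,rmq\,h^2\Bigl(h(\ba)+rq\log\frac{12h}{\Lambda}\Bigr).
$$
Then $1$ and the $rmq$ elements $\Phi_s(j/q,\alpha_i/\beta)$ of $K_v$, where $0\le j<q$, $1\le i\le m$ and $1\le s\le r$, are linearly independent over $K$.
\end{corollary}

\begin{remark}
In Theorem~\ref{main}, the term $h(\ba)$ cannot be replaced by $o(h(\ba))$. Take $\ba=(b,-b,1)$ and $\beta=b^2$ with an integer $b\ge2$. Then $\Lambda=h(\ba)=\log b$ and $h=2\log b$, whereas $\Li_s(1/b^2)=2^{s-1}\bigl(\Li_s(1/b)+\Li_s(-1/b)\bigr)$.
\end{remark}

\section{Construction of Pad\'e type approximants}

Dividing $\ba$ and $\beta$ by $\alpha_1$ changes neither the points $\alpha_i/\beta$ nor $h$, $h(\ba)$, $\Lambda$. We therefore assume in the proofs that $\alpha_1=1$, so that $\|\ba\|_v\ge1$ for all $v$, and we put $\xi=1/\beta$. We fix a vector $\bc\in K^{rm}$ such that $c_{i,r}\ne0$ for some $i$, and an integer $L\ge1$.

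\begin{notation}
(i) Put $\omega_i(y)=\sum_{s=1}^r c_{i,s}(-y)^{s-1}/(s-1)!$ and
$$
\Omega(z,y)=\sum_{i=1}^m\omega_i(y)\frac{\alpha_iz}{1-\alpha_iz},\qquad
F(z,y)=\sum_{i=1}^m\sum_{s=1}^rc_{i,s}\sum_{j=0}^{s-1}\frac{(-y)^j}{j!}\,\Phi_{s-j}(x,\alpha_iz).
$$
The series $F\in K[[z]][y]$ has degree at most $r-1$ in $y$, and $F(\xi,0)$ is the linear form of Definition~\ref{defrel}.

(ii) Define a derivation $\partial$ of $K((z))[y]$ and a derivation $\cD$ of $K(z)[y,X]$ by
$$
\partial=z\frac{\partial}{\partial z}+\frac{\partial}{\partial y},\qquad
\cD=z\frac{\partial}{\partial z}+\frac{\partial}{\partial y}+(\Omega-xX)\frac{\partial}{\partial X}.
$$

(iii) Let $\cT=\{(j,k)\in\Z^2 : 0\le k\le L,\ 0\le j\le(r-1)(L-k)\}$, and let $\cM$ be the $K(z)$-vector space spanned by the monomials $y^jX^k$ with $(j,k)\in\cT$. Put
$$
u=(r-1)L+1,\qquad R=\dim\cM=\sum_{k=0}^L\bigl(u-k(r-1)\bigr)=\frac{(L+1)(u+1)}{2}.
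$$
For $N\ge1$, let $\cM_N$ be the set of elements of $\cM$ whose coefficients are polynomials in $z$ of degree less than $N$. It has dimension $NR$ over $K$.
\end{notation}

By \eqref{diffeq}, the sum over $j$ in $(\partial+x)F$ telescopes, and we get $(\partial+x)F=\Omega$. Hence
\begin{equation}\label{chain}
(\cD Q)(z,y,F)=\partial\bigl(Q(z,y,F)\bigr)\qquad(Q\in K(z)[y,X]).
\end{equation}
For $g\in K(z)$ we have
\begin{equation}\label{action}
\cD(g\,y^jX^k)=(zg'-kxg)\,y^jX^k+jg\,y^{j-1}X^k+kg\,\Omega\,y^jX^{k-1}.
\end{equation}
Thus $\cM$ is stable under $\cD$. Also, $Q(z,y,F)$ has degree less than $u$ in $y$ for every $Q\in\cM$.

From now on, $n$ is an integer tending to infinity. The constants $C$, $C_v$ and those implied by $O(\cdot)$ and $o(\cdot)$ may depend on all the fixed data, including $\bc$ and $L$, but not on $n$ or on the approximants. We always take $C_v\ge1$, with $C_v=1$ for almost all places.

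Let $D_x(l)$ be the least common multiple of the integers $q(1+x),\ldots,q(l+x)$, with $D_x(0)=1$. The prime number theorem in arithmetic progressions gives $\log D_x(l)=\delta(x)l+o(l)$; see \cite{BKS}. Put $D_{x,L}(l)=\prod_{j=1}^LD_x(\lfloor l/j\rfloor)$, so that
\begin{equation}\label{pnt}
\log D_{x,L}(l)=\delta(x)H_L\,l+o(l).
\end{equation}

\begin{lemma}\label{denom}
{\rm(i)} If $l_1,\ldots,l_k$ are positive integers with $k\le L$ and $l_1+\cdots+l_k\le l$, then $\prod_jq(l_j+x)$ divides $D_{x,L}(l)$.

{\rm(ii)} Let $k\le L$ and $l'\le l$, and let $e$ be the coefficient of a monomial $z^{l'}y^j$ in $F^k$. Then
$$
|e|_v\le C_v\|\ba\|_v^l\times\begin{cases}(l+1)^L&\text{if }v\mid\infty,\\ |D_{x,L}(l)|_v^{-r}&\text{if }v\nmid\infty.\end{cases}
$$
In both cases the last factor is at most $(q(l+1))^{rL}$.
\end{lemma}

\begin{proof}
If $l_1\ge\cdots\ge l_k$, then $l_j\le l/j$, which gives (i). The number $e$ is a sum of $O((l+1)^L)$ terms. Each term is the product of an element of a fixed finite subset of $K$ with
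$\prod_{\nu=1}^k\alpha_{i_\nu}^{l_\nu}(l_\nu+x)^{-s_\nu}$, where $1\le s_\nu\le r$ and $\sum l_\nu=l'$. So (ii) follows from (i). The last assertion holds because $|D_x(l)|_v^{-1}\le q(l+1)$ for $v\nmid\infty$.
\end{proof}

We use Siegel's lemma in the form of Bombieri and Vaaler \cite{BV}, \cite[\S2.9]{BG}. A system of at most $M$ non-zero homogeneous linear equations $\ell_\nu=0$ over $K$ in $M'>M$ unknowns has a non-zero solution over $K$ of height at most
$$
\frac1{M'-M}\sum_\nu\Bigl(h(\ell_\nu)+\frac12\log M'\Bigr)+c_K,
$$
where $c_K$ depends only on $K$. Put
$$
A=h(\ba)+r\,\delta(x)H_L .
$$

\begin{proposition}\label{pade}
Fix $0<\varepsilon\le1$ and put $N=\lceil(u+\varepsilon)n/R\rceil$. There is a non-zero $P\in\cM_N$ such that
$$
P(z,y,F)\in z^nK[[z]][y],\qquad h(P)\le\frac{uA}{2\varepsilon}\,n+o(n).
$$
\end{proposition}

\begin{proof}
We require the coefficient of $z^ly^j$ in $P(z,y,F)$ to vanish for $0\le l<n$ and $0\le j<u$. These are $un$ linear equations in $NR\ge un+\varepsilon n$ unknowns. By Lemma~\ref{denom} and \eqref{pnt}, the equation of index $(l,j)$, if it is non-zero, has height at most $Al+o(n)$. The sum of the heights is therefore at most $uAn^2/2+o(n^2)$, and Siegel's lemma gives the result.
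\end{proof}

\section{Metric estimates}

We now expand the approximants at $z=\xi$. Since $S$ is non-empty, $\beta\ne\alpha_i$ for all $i$. Put $\eta_i=\alpha_i/(\beta-\alpha_i)$. Then
\begin{equation}\label{heights}
h(1,\xi)\le h,\qquad h(1,\eta_1,\ldots,\eta_m)\le\sum_{i=1}^mh(\beta-\alpha_i,\alpha_i)\le m(h+\log2).
\end{equation}
For $\gamma\in\overline{K}$, define the formal power series
\begin{equation}\label{leaf}
G_\gamma(t)=(1+t)^{-x}\Bigl(\gamma+\sum_{i=1}^m\int_0^t(1+\tau)^x\,\omega_i\bigl(\log(1+\tau)\bigr)\frac{\eta_i\,d\tau}{1-\eta_i\tau}\Bigr).
\end{equation}
Let $\psi_\gamma:K(z)[y,X]\to K(\gamma)((t))$ be the homomorphism of $K$-algebras given by
$$
z\longmapsto\xi(1+t),\qquad y\longmapsto\log(1+t),\qquad X\longmapsto G_\gamma(t).
$$
It sends $\alpha_iz/(1-\alpha_iz)$ to $(1+t)\eta_i/(1-\eta_it)$. Checking on $z$, $y$ and $X$, we obtain
\begin{equation}\label{psiD}
\psi_\gamma\circ\cD=(1+t)\frac{d}{dt}\circ\psi_\gamma .
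\end{equation}
Write $[t^\kappa]$ for the coefficient of $t^\kappa$. The operator $\vartheta=(1+t)\,d/dt$ satisfies $\vartheta(\vartheta-1)\cdots(\vartheta-\kappa+1)=(1+t)^\kappa(d/dt)^\kappa$. Hence
\begin{equation}\label{taylor}
[t^\kappa]\,\psi_\gamma(Q)=\Bigl(\binom{\cD}{\kappa}Q\Bigr)(\xi,0,\gamma)\qquad(Q\in K[z,y,X]).
\end{equation}

In the rest of this section we suppose that $(\bc,f)$ is a relation of degree $d$ on $S$, and that $\gamma$ is a root of $f$. For $v\in S$, the $K$-embedding $K(\gamma)\to K_v$ which sends $\gamma$ to $F(\xi,0)$ defines a place $\tilde v$ of $K(\gamma)$, with $n_{\tilde v}=n_v/d$. For a place $w$ of $K(\gamma)$ and an integer $\kappa\ge0$, put
$$
\varrho_w=\max(1,|\eta_1|_w,\ldots,|\eta_m|_w),\qquad
\mu_\kappa=q^\kappa\prod_{p\mid q}p^{\lfloor\kappa/(p-1)\rfloor},\qquad
E_\kappa=\mu_\kappa\,D_{0,L}(\kappa)^r .
$$

\begin{lemma}\label{metric}
Let $n\ge2$, $N\le2n$, $0\le\kappa\le2n$ and $P\in\cM_N$. Put $\Theta=[t^\kappa]\psi_\gamma(P)$.

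{\rm(i)} At every place $w$ of $K(\gamma)$ we have $|\Theta|_w\le U_w$, where
$$
U_w=C_w\,(n^C2^N)^{\epsilon_w}\,\|P\|_w\,\max(1,|\xi|_w)^N\,\varrho_w^\kappa\,\max(1,|E_\kappa|_w^{-1}).
$$

{\rm(ii)} If $P(z,y,F)\in z^nK[[z]][y]$, then for every $v\in S$ we have
$$
|\Theta|_{\tilde v}\le n^C\Bigl(2^{\epsilon_v}\frac{\|\ba\|_v}{|\beta|_v}\Bigr)^nU_{\tilde v}.
$$
\end{lemma}

\begin{proof}
(i) The image of $z^\nu y^jX^k$ under $\psi_\gamma$ is $\xi^\nu(1+t)^\nu\log^j(1+t)\,G_\gamma(t)^k$. The coefficients of $(1+t)^\nu$ are non-negative integers with sum at most $2^N$. It is therefore enough to bound the coefficients of index at most $\kappa$ in $\log^j(1+t)\,G_\gamma^k$, for $(j,k)\in\cT$.

Let $w$ be finite. Expand this product by means of \eqref{leaf}. Each term of degree at most $\kappa$ in $t$ has a coefficient which is a product of the following factors:
\begin{itemize}
\item an element of a fixed finite subset of $K(\gamma)$;
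\item a monomial of degree at most $\kappa$ in $\eta_1,\ldots,\eta_m$;
\item binomial coefficients $\binom{\pm x}{l}$, the sum of the indices $l$ being at most $\kappa$;
\item at most $L$ factors $1/l$ coming from the integrations, the sum of these $l$ being at most $\kappa$;
\item at most $j+(r-1)k\le(r-1)L$ factors $1/l$ coming from the logarithms, the sum of these $l$ being again at most $\kappa$.
\end{itemize}
We have $\mu_l\binom{\pm x}{l}\in\Z$, and $\mu_l\mu_{l'}$ divides $\mu_{l+l'}$. Split the factors of the last kind into $r-1$ groups of at most $L$, and apply Lemma~\ref{denom}~(i) with $x=0$. This shows that $E_\kappa$ is a common denominator for the product of the factors of the last three kinds, and the bound follows.

Let $w$ be archimedean. The series $(1+t)^{\pm x}$, $\log(1+t)$ and $\eta_i/(1-\eta_it)$ are majorized coefficientwise by a constant multiple of $(1-\varrho_wt)^{-1}$. A majorant $(1-\varrho_wt)^{-e}$ with $e\ge1$ has non-decreasing coefficients, so it remains a majorant after integration from $0$. Hence $\log^j(1+t)\,G_\gamma^k$ is majorized by $C(1-\varrho_wt)^{-C}$. After enlarging $C$, its coefficients of index at most $\kappa$ are bounded by $n^C\varrho_w^\kappa$.

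(ii) Put $\lambda=2^{\epsilon_v}\|\ba\|_v|\xi|_v$. If $\lambda\ge1$, the claim follows from (i). Suppose that $\lambda<1$, and write $P(z,y,F)=\sum_{l\ge n}z^lP_l(y)$. By \eqref{chain},
$$
\Bigl(\binom{\cD}{\kappa}P\Bigr)(z,y,F)=\sum_{l\ge n}\binom{\partial}{\kappa}\bigl(z^lP_l(y)\bigr).
$$
The coefficients of $\binom{\cD}{\kappa}P$ have no finite poles other than the $1/\alpha_i$. Their Taylor series at $0$ therefore converge for $|z|_v\|\ba\|_v<1$, and so does $F$. We may thus put $z=\xi$ and $y=0$. Applying \eqref{taylor} on both sides, we get in $K_v$
$$
\Theta=\sum_{l\ge n}\xi^l\,[t^\kappa]\Bigl((1+t)^lP_l\bigl(\log(1+t)\bigr)\Bigr).
$$
Lemma~\ref{denom}~(ii) gives $\|P_l\|_v\le l^C\|P\|_v\|\ba\|_v^l$ for $l\ge n$. Moreover, $\deg P_l<u$ and
$$
\bigl|[t^\kappa]\,(1+t)^l\log^j(1+t)\bigr|_v\le2^{\epsilon_vl}(\kappa+1)^j .
$$
So the $l$-th term has absolute value at most $l^C\lambda^l\|P\|_v$, with a larger $C$. Summing over $l\ge n$ and using $\|P\|_v\le U_{\tilde v}$, we obtain (ii).
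\end{proof}

Put
$$
B=m(h+\log2)+\log\mu(x)+rH_L .
$$

\begin{proposition}\label{product}
Under the assumptions of Lemma~{\rm\ref{metric}~(ii)}, if $\Theta\ne0$, then
$$
\frac nd\,(\Lambda-\log2)\le h(P)+N(h+\log2)+\kappa B+o(n).
$$
\end{proposition}

\begin{proof}
Apply the product formula to $\Theta$ in $K(\gamma)$. Use Lemma~\ref{metric}~(ii) at the places $\tilde v$ with $v\in S$, and Lemma~\ref{metric}~(i) at all other places. Since $n_{\tilde v}=n_v/d$ and $\sum_vn_v\epsilon_v=1$, we get
$$
0\le h(P)+N\bigl(h(1,\xi)+\log2\bigr)+\kappa\,h(1,\eta_1,\ldots,\eta_m)+\log E_\kappa-\frac nd(\Lambda-\log2)+O(\log n).
$$
By \eqref{pnt}, $\log E_\kappa\le\kappa(\log\mu(x)+rH_L)+o(n)$. We conclude by \eqref{heights}.
\end{proof}

\section{A non-vanishing statement and the end of the proof}

It remains to find a small $\kappa$ with $\Theta\ne0$. The next proposition bounds $\kappa$, up to a constant, by the excess of the number of unknowns over the number of equations in Proposition~\ref{pade}.

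\begin{proposition}\label{zero}
Let $n,N,d$ be positive integers with $NR\ge un$ and $n>(d-1)N+mR^2$. Let $P\in\cM_N$ be non-zero and satisfy $P(z,y,F)\in z^nK[[z]][y]$. Suppose that $\psi_{\gamma}(P)\in t^\kappa\overline{K}[[t]]$ for $d$ distinct elements $\gamma=\gamma_0,\ldots,\gamma_{d-1}$ of $\overline{K}$. Then
$$
d\kappa\le NR-un+(m+1)R^2 .
$$
\end{proposition}

\begin{proof}
Let $\cN\subset\cM$ be the $K(z)$-span of all the $\cD^\nu P$, and let $\rho$ be its dimension. Then $\cN$ is stable under $\cD$, and $P,\cD P,\ldots,\cD^{\rho-1}P$ is a basis of $\cN$.

Order the exponents $(j,k)$ first by $k$ and then by $j$. For $\iota=(j,k)$, write $[\iota]Q$ for the coefficient of $y^jX^k$ in $Q$. Let $I\subset\cT$ be the set of leading exponents of the non-zero elements of $\cN$. It has $\rho$ elements. Let $(Q_\iota)_{\iota\in I}$ be the reduced echelon basis of $\cN$. Thus $Q_\iota$ has leading exponent $\iota$ and leading coefficient $1$, and $[\iota']Q_\iota=0$ for $\iota'\in I\setminus\{\iota\}$. We have
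\begin{equation}\label{echelon}
Q=\sum_{\iota\in I}\bigl([\iota]Q\bigr)\,Q_\iota\qquad(Q\in\cN).
\end{equation}

\smallskip
\emph{Step 1: the coefficients of the $Q_\iota$ have no pole in $\overline{K}^\times$.}
The derivation $\cD$ acts on $\bigwedge^\rho\cM$ by the Leibniz rule. In the basis of wedge products of monomials, this action has the form $z\,d/dz+\Gamma(z)$. By \eqref{action}, the finite poles of the matrix $\Gamma$ are simple and lie among the $1/\alpha_i$. The residue at $1/\alpha_i$ is induced by a multiple of $\omega_i(y)\,\partial/\partial X$. It lowers the total degree in $X$, so it is nilpotent.

For $\iota=(j,k)\in I$, formulas \eqref{action} and \eqref{echelon} show that $(\cD+kx)Q_\iota$ is a combination of the $Q_{\iota'}$ with $\iota'<\iota$. Hence $W=\bigwedge_{\iota\in I}Q_\iota$ satisfies $zW'+\Gamma W=\sigma W$ for some $\sigma\in\Q$. Suppose that $W=W_0(z-a)^{-e}+\cdots$ with $a\ne0$, $e\ge1$ and $W_0\ne0$. Comparing the coefficients of $(z-a)^{-e-1}$ gives $(\mathrm{Res}_a\Gamma)W_0=ea\,W_0$, which is impossible for a nilpotent matrix. So $W$ has no pole in $\overline{K}^\times$. Every non-zero coefficient of $Q_\iota$ is, up to sign, a coordinate of $W$, and the claim follows.

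\smallskip
\emph{Step 2: the shape of $I$.}
Let $\iota=(j,k)\in I$. If $j\ge1$, put $g=[(j-1,k)]Q_\iota$. By \eqref{action}, no exponent larger than $(j-1,k)$ occurs in $(\cD+kx)Q_\iota$, and the coefficient of $y^{j-1}X^k$ there is $j+zg'$. This is non-zero, because $1/z$ has no rational primitive. Hence $(j-1,k)\in I$.

If $k\ge1$, choose $i$ with $\deg\omega_i=r-1$. Write \eqref{echelon} for $Q=\cD Q_\iota$, multiply by $1-\alpha_iz$, and put $z=1/\alpha_i$. This is allowed by Step~1. We find that
$$
\omega_i(y)\,\frac{\partial Q_\iota}{\partial X}(1/\alpha_i,y,X)
$$
is a $K$-linear combination of the $Q_{\iota'}(1/\alpha_i,y,X)$. Its leading exponent $(j+r-1,k-1)$ therefore belongs to $I$.

It follows that $I=\{(j,k):0\le j<u_k\}$ for certain integers $u_k\ge0$, where $u_k=0$ for $k>L$, and $u_{k-1}\ge u_k+r-1$ whenever $k\ge1$ and $u_k>0$. In particular $1\le u_0\le u$, we have $Q_{(j,0)}=y^j$ for $j<u_0$, and
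\begin{equation}\label{slope}
\frac{\rho}{u_0}\le\sum_{k=0}^L\max\Bigl(0,1-\frac{k(r-1)}{u_0}\Bigr)\le\sum_{k=0}^L\Bigl(1-\frac{k(r-1)}{u}\Bigr)=\frac Ru .
\end{equation}

\smallskip
\emph{Step 3: a determinant.}
Put
$$
\Delta(z)=\det\bigl([\iota]\cD^\nu P\bigr)_{\iota\in I,\ 0\le\nu<\rho}.
$$
By \eqref{echelon}, this is a non-zero rational function. The coefficients of $\cD^\nu P$ have poles only at the $1/\alpha_i$, of order at most $\nu$, and at infinity, of order less than $N$. So $\Delta$ has at most $\rho N+mR^2$ poles on the projective line, counted with multiplicity, and
\begin{equation}\label{count}
\ord_0\Delta+\ord_\xi\Delta\le\rho N+mR^2,\qquad\ord_\xi\Delta\ge0 .
\end{equation}

We use the following observation twice. Let $J\subset I$. For $\iota\in J$, replace the map $[\iota]$ in the definition of $\Delta$ by a $K(z)$-linear map $\lambda_\iota$ from $\cN$ to a fixed extension field of $K(z)$. By \eqref{echelon}, the determinant is then multiplied by $\det(\lambda_\iota(Q_{\iota'}))_{\iota,\iota'\in J}$.

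First take $J=\{(j,0):0\le j<u_0\}$, and let $\lambda_{(j,0)}(Q)\in K((z))$ be the coefficient of $y^j$ in $Q(z,y,F)$. Since $Q_{(j,0)}=y^j$, the determinant is unchanged. By \eqref{chain}, the $u_0$ new rows are divisible by $z^n$, while the other rows are regular at $0$. Hence
\begin{equation}\label{ord0}
\ord_0\Delta\ge u_0n .
\end{equation}

If $u_{d-1}=0$, then $\rho\le(d-1)u_0$. In that case \eqref{count} and \eqref{ord0} give $n\le(d-1)N+mR^2$, contrary to the hypothesis. So $I$ contains $J=\{(0,k):0\le k<d\}$. For this $J$, take $\lambda_{(0,k)}=\psi_{\gamma_k}$, where $K(z)$ is embedded in $\overline{K}((t))$ by $z=\xi(1+t)$. By Step~1, $Q_{(0,k)}(\xi,0,X)$ is well defined, and it is a monic polynomial of degree $k$. The multiplier is therefore a power series in $t$ whose constant term is the Vandermonde determinant of $\gamma_0,\ldots,\gamma_{d-1}$, so it is a unit. By \eqref{psiD}, the entries of the $d$ new rows have order at least $\kappa-\rho$ in $t$, while the other rows are regular at $\xi$. Hence
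\begin{equation}\label{ordxi}
\ord_\xi\Delta\ge d(\kappa-\rho)\ge d\kappa-R^2 ,
\end{equation}
where we used $d\le\rho\le R$.

Combining \eqref{count}, \eqref{ord0} and \eqref{ordxi}, we get $d\kappa\le\rho N-u_0n+(m+1)R^2$. Finally, \eqref{slope} gives
$$
\rho N-u_0n\le\frac{u_0}{u}(NR-un)\le NR-un .\qedhere
$$
\end{proof}

\begin{proposition}\label{key}
If there is a relation of degree at most $d$ on $S$, then for every integer $L\ge1$
\begin{equation}\label{keyineq}
\Lambda\le\log2+\frac{2d(h+\log2)}{L+1}+\sqrt{2duAB}.
\end{equation}
\end{proposition}

\begin{proof}
The right-hand side increases with $d$ and with $r$. We may therefore assume that the relation $(\bc,f)$ has degree exactly $d$, and that $c_{i,r}\ne0$ for some $i$. Put $\varepsilon=\sqrt{duA/(2B)}$, so that the last term of \eqref{keyineq} is $2\varepsilon B$. If $\varepsilon>1$ or $L+1<2d$, then \eqref{keyineq} follows from $\Lambda\le h\le B$. So assume that $\varepsilon\le1$ and $L+1\ge2d$.

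For large $n$, let $N$ and $P$ be as in Proposition~\ref{pade}. Since $R=(L+1)(u+1)/2$, we have
$$
N\le\frac{2n}{L+1}+1\le\frac nd+1,\qquad \varepsilon n\le NR-un\le\varepsilon n+R .
$$
In particular $n>(d-1)N+mR^2$ for large $n$. As $\gamma$ runs over the $d$ roots of $f$, the series $\psi_\gamma(P)$ are conjugate over $K$, so they have the same order $\kappa$. By Proposition~\ref{zero}, this order is finite and $\kappa\le\varepsilon n/d+O(1)$.

We apply Proposition~\ref{product} with this $\kappa$, multiply by $d/n$, and let $n$ tend to infinity. We obtain
$$
\Lambda-\log2\le\frac{duA}{2\varepsilon}+\frac{2d(h+\log2)}{L+1}+\varepsilon B .
$$
Since $duA/(2\varepsilon)=\varepsilon B$, this is \eqref{keyineq}.
\end{proof}

\begin{proof}[Proof of Theorems {\rm\ref{main}} and {\rm\ref{general}}]
Put $A^*=h(\ba)+r\delta(x)\log(12dh/\Lambda)$. As $\Lambda\le h$, we have $A^*\ge\delta(x)\log12$, and \eqref{cond} implies $\Lambda\ge32A^*$. In particular $\log2\le0.009\,\Lambda$. Choose
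$$
L=\lfloor6dh/\Lambda\rfloor\ge6 .
$$
For $L\ge6$ we have $H_L\le\log(2L)$. Hence $A\le A^*$ and $rH_L\le A^*$. Also $\log\mu(x)\le2\log q\le2\delta(x)\le A^*$. Therefore
$$
B\le1.009\,mh+2A^*\le1.08\,mh,\qquad u\le rL\le6drh/\Lambda .
$$
By \eqref{cond},
$$
2duAB\le\frac{12.96\,d^2rm\,h^2A^*}{\Lambda}\le0.405\,\Lambda^2\le(0.637\,\Lambda)^2 .
$$
Moreover $2d(h+\log2)/(L+1)\le1.009\,\Lambda/3\le0.337\,\Lambda$. So the right-hand side of \eqref{keyineq} is at most $0.983\,\Lambda$, and Proposition~\ref{key} excludes any relation of degree at most $d$. This proves Theorem~\ref{general}. A non-trivial linear relation over $K$ between the numbers \eqref{values} is a relation of degree $1$ on $\{v\}$, so Theorem~\ref{main} follows.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{rational}}]
Take $K=\Q$, $v=\infty$, $m=1$, $x=0$, $\alpha_1=a$ and $\beta=b$. Put $\ell=\log b$, so that $\log\ell\ge1$. We have $\Lambda=\log(b/|a|)\le h\le\ell$. The hypothesis gives $\Lambda\ge3\ell^{2/3}$, whence $\ell\ge27$ and $12h/\Lambda\le4\ell^{1/3}\le\ell^{5/6}$. Thus
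$$
32\,r^2h^2\log(12h/\Lambda)\le27\,r^2\ell^2\log\ell\le\Lambda^3,
$$
and Theorem~\ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary {\rm\ref{shifts}}]
Let $\ba'$ be the vector of all the $q$-th roots of $\alpha_1,\ldots,\alpha_m$. It has $qm$ distinct coordinates. Let $\beta'$ be a $q$-th root of $\beta$, put $K'=K(\ba',\beta')$, and let $S'$ be the set of all places of $K'$ above $v$. If $\theta\in K'$ satisfies $\theta^q=\alpha_i/\beta$, then at every place of $S'$
$$
\Phi_s(j/q,\alpha_i/\beta)=q^{s-1}\theta^{-j}\sum_{\zeta^q=1}\zeta^{-j}\,\Li_s(\zeta\theta)-e_{j,s}\qquad(0\le j<q),
$$
where $e_{0,s}=0$ and $e_{j,s}=(q/j)^s$ for $j>0$. The matrix $(\zeta^{-j})$ is invertible. So a non-trivial linear relation over $K$ between the numbers of the corollary yields a relation of degree $1$ on $S'$ for $\ba'$ and $\beta'$, with $x=0$. For these new data, $\Lambda$, $h$ and $h(\ba)$ are divided by $q$, and $m$ is multiplied by $q$. The hypothesis is then exactly \eqref{cond} with $d=1$, and Theorem~\ref{general} gives a contradiction.
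\end{proof}

\section{Examples}

In the following examples $x=0$ and the place is archimedean. We use \eqref{cond} in the equivalent form
$\Lambda\ge32\,d^2rm\,(h/\Lambda)^2\bigl(h(\ba)+r\log(12dh/\Lambda)\bigr)$.

\begin{example}
Let $0<\varepsilon<1$, and let $a,b$ be integers with
$$
0<|a|\le b^{1-\varepsilon},\qquad\log b\ge32\,r^2\varepsilon^{-3}\log(12/\varepsilon).
$$
Here $\Lambda\ge\varepsilon\log b$ and $h\le\log b$. Hence $1,\Li_1(a/b),\ldots,\Li_r(a/b)$ are linearly independent over $\Q$. For instance, all numerators $0<|a|\le\sqrt b$ are allowed once $\log b\ge814\,r^2$.
\end{example}

\begin{example}
Take $r=m=10$, $\ba=(a,2a,\ldots,10a)$ and $\beta=b$, where $a,b$ are coprime positive integers with $10a\le b^{9/10}$. Then $h(\ba)=\log10$, $h=\log b$ and $\Lambda\ge h/10$. Since
$$
32\cdot10^5\,(\log10+10\log120)<1.7\cdot10^8,
$$
the $101$ numbers $1$ and $\Li_s(ia/b)$, $1\le i,s\le10$, are linearly independent over $\Q$ when $\log b\ge1.7\cdot10^8$. Condition \eqref{old} requires $10a<b^{1/101}$.
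\end{example}

\begin{example}
Let $K\subset\C$ be a number field of degree $D$. Let $\beta\in K$ be an algebraic integer none of whose conjugates has larger modulus. Then $h\le\log|\beta|\le D\Lambda$. Hence $1,\Li_1(1/\beta),\ldots,\Li_r(1/\beta)$ are linearly independent over $K$ whenever
$$
\log|\beta|\ge32\,D^3r^2\log(12D).
$$
This applies to $\beta=b\sqrt2$ and $K=\Q(\sqrt2)$, for every integer $b$ with $\log b\ge814\,r^2$. In that case $\Lambda=h/2$, so \eqref{old} fails for all $b$ and $r$.
\end{example}

\begin{example}
Let $b$ be an integer with $\log|b|\ge32\,d^2r^2\log(12d)$. For $K=\Q$ and the point $1/b$ we have $\Lambda=h=\log|b|$. By Theorem~\ref{general}, no non-trivial rational linear combination of $\Li_1(1/b),\ldots,\Li_r(1/b)$ is an algebraic number of degree at most $d$.
\end{example}

\end{document}
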